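\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemm}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\val}{\operatorname{val}}

\title{Invariant dendrites give Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Anosov flows by forgetting how a leaf space sits in a bifoliated plane and choosing a new planar structure on it. Our main application is in dimension $4$. Let $M$ be the mapping torus of a pseudo-Anosov homeomorphism of a surface of genus $g$ that fixes its prongs. We prove that an integer $k$ is the Euler number, on the fiber, of a circle bundle over $M$ carrying an Anosov flow if and only if $|k|\leq 2g-2$. The method also applies where there is no plane to start from. We show that every hyperbolic free-by-cyclic group virtually acts on the circle with an equivariant Peano curve onto its boundary, and that its geodesic flow is a finite-to-one factor of an Anosov flow in dimension $3$.
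\end{abstract}

\maketitle

\section{Introduction}

An Anosov flow in dimension $3$ is encoded by the action of the fundamental group on a bifoliated plane \cite{Ba95}, and the actions obtained in this way are now well understood. Iakovoglou \cite{Ia1} showed that an orientation preserving action with a strong Markovian family is Anosov-like. Realization theorems, which produce a flow from an action, were obtained in \cite{BFM,BI,MT}.

Much less is known in dimension $4$. Verjovsky's conjecture predicted that every Anosov flow in this dimension is a suspension. It was recently disproved by S.~Fenley, K.~Mann and R.~Potrie \cite{FMP}, whose flows also come from group actions, this time on the circle.

\begin{defi}[Cannon--Thurston map]\label{d.ct}
Let $G$ be a hyperbolic group acting on a space $X$, which is a circle or a dendrite (see Section \ref{s.dendrites}). A \emph{Cannon--Thurston map} is a continuous equivariant map $X\to\partial G$ that is constant on no arc. Actions on the circle are always assumed to preserve the orientation.
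\end{defi}

\begin{theorem}[{\cite[Theorem 1.2]{FMP}}]\label{t.fmp}
Let $M$ be a closed hyperbolic manifold, $\rho$ a minimal action of $\pi_1(M)$ on $S^1$, and $\xi:S^1\to\partial\widetilde M$ a continuous equivariant map. If Lebesgue almost every point has a single preimage, then the circle bundle $N_\rho=(\widetilde M\times S^1)/\pi_1(M)$ carries a smooth codimension one Anosov flow.
\end{theorem}

The authors of \cite{FMP} ask for a classification of such actions. Two basic parts of this problem are the following.

\begin{ques}\label{q.main}
Which circle bundles over a hyperbolic $3$-manifold carry an Anosov flow? Which hyperbolic groups act on the circle with a Cannon--Thurston map?
\end{ques}

One dimension lower, the answer to the first question is very restrictive. By a theorem of Ghys \cite{Gh84}, an oriented circle bundle over a surface of genus $g\geq2$ carries an Anosov flow only if its Euler number divides $2g-2$. The examples of \cite{FMP} use the circle at infinity of a quasigeodesic pseudo-Anosov flow on $M$. For the suspension flow of a fibered manifold, this circle and its finite covers again give only Euler numbers that divide $2g-2$ on the fiber.

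Our main result is that the divisibility condition disappears in dimension $4$. Only the Milnor--Wood inequality remains.

\begin{theorem}\label{t.main}
Let $S$ be a closed oriented surface of genus $g\geq 2$. Let $\varphi$ be an orientation preserving pseudo-Anosov homeomorphism of $S$ that fixes every prong of every singularity, and let $M$ be its mapping torus. For $k\in\Z$, the following are equivalent:
\begin{enumerate}
\item some oriented circle bundle over $M$ with Euler number $k$ on $S$ carries a smooth Anosov flow;
\item $|k|\leq 2g-2$.
\end{enumerate}
\end{theorem}

Every pseudo-Anosov homeomorphism has a power that fixes its prongs. For many manifolds, the theorem answers the first part of Question \ref{q.main} completely.

\begin{coro}\label{c.main}
Let $\varphi$ be an orientation preserving pseudo-Anosov homeomorphism of $S$, with mapping torus $M$. Let $N$ be an oriented circle bundle over $M$, with Euler number $k$ on $S$.
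\begin{enumerate}
\item Suppose that $\varphi$ fixes its prongs and that $H_1(M;\Z)\cong\Z$. Then $N$ carries an Anosov flow if and only if $|k|\leq 2g-2$.
\item Suppose that no eigenvalue of $\varphi$ on $H_1(S;\R)$ is a root of unity. Then the pull-back of $N$ to some finite cover of $M$ carries an Anosov flow if and only if $|k|\leq 2g-2$.
\end{enumerate}
\end{coro}

The hypotheses of Item (1) are satisfied in every genus (Example \ref{e.chain}).

Our method also applies to the second part of Question \ref{q.main}. Let $F$ be a non-abelian free group of finite rank. The group $F\rtimes_\varphi\Z$ is hyperbolic exactly when $\varphi$ is atoroidal, that is, has no non-trivial periodic conjugacy class \cite{Br}. Such a group is not virtually a $3$-manifold group: it has cohomological dimension $2$, Euler characteristic $0$, and no subgroup $\Z^2$. It nevertheless has an invariant Peano curve, as a fibered hyperbolic $3$-manifold does \cite{CT}.

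\begin{theorem}\label{t.free}
For every atoroidal automorphism $\varphi$ of $F$ there is $n\geq1$ such that $F\rtimes_{\varphi^n}\Z$ has a faithful minimal action on the circle with a uniformly finite-to-one Cannon--Thurston map.
\end{theorem}

These circle actions lead back to flows in dimension $3$.

\begin{theorem}\label{t.three}
Let $G$ be a hyperbolic group $F\rtimes\Z$, or the fundamental group of a closed hyperbolic $3$-manifold. There exist a transitive Anosov flow on a closed $3$-manifold $W$ and a continuous, uniformly finite-to-one map from $W$ onto the phase space of the geodesic flow of $G$, sending orbits onto orbits.
\end{theorem}

The three theorems rest on one observation. The Peano curve of a fibered manifold factors through the compactified stable leaf space, which is a dendrite. The circle at infinity is recovered by walking around this dendrite, and the walk only depends on a cyclic order at each branch point. Any other invariant choice of cyclic orders gives another circle action, and the resulting curve is still continuous.

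Several ingredients have been used before. Circle actions were built from cyclically ordered trees by Calegari and Dunfield \cite{CD}. Changing the cyclic orders to obtain new actions is the recalibration of Boyer, Gordon and Hu \cite{BGH}, introduced to study left-orderability. Coulbois and Minervino \cite{CM} walk around the trees of certain free group automorphisms to obtain interval exchanges. The dendrite that we use for free-by-cyclic groups is due to Field \cite{Fi}; see \cite{KL} for the fully irreducible case. For other recent work on invariant Peano curves of $3$-manifold groups, see \cite{Bu,CL}.

We do not classify the Anosov flows on a given bundle. When $H_1(M;\Z)\neq\Z$, we also do not decide which of the bundles with a given Euler number on $S$ carry one.

\section{Preliminaries}

\subsection{On hyperbolic groups and their geodesic flows}

Throughout the paper, $G$ is a torsion-free, non-elementary hyperbolic group and $d$ is a metric on $\partial G$. The attracting and repelling fixed points of $h\neq1$ are denoted by $h^+$ and $h^-$. We use the following standard facts.

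\begin{enumerate}[label=(H\arabic*)]
\item The action on $\partial G$ is faithful and minimal. The stabilizer of a point is trivial or infinite cyclic.
\item If $g_n^{-1}\to a$ and $g_n\to b$ in $G\cup\partial G$, with $a,b\in\partial G$, then $g_n$ converges to the constant $b$ uniformly on compact subsets of $\partial G-\{a\}$.
\item There is $\delta_0>0$ with the following property. For every $a\in\partial G$ there are a sequence $(g_n)$ and points $a',b'\in\partial G$ such that
$$g_n^{-1}\to a,\qquad g_na\to a',\qquad g_n\to b',\qquad d(a',b')>\delta_0 .$$
We call $(g_n)$ a \emph{zooming sequence} at $a$. It is obtained by taking $g_n^{-1}$ along a geodesic ray from $1$ to $a$ and passing to a subsequence.
\end{enumerate}

Let $\partial^2G$ be the space of pairs of distinct points of $\partial G$. Following Gromov, Mineyev \cite{Mi} constructed a proper cocompact action of $G$ on $\partial^2G\times\R$ of the form
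$$g(a,b,t)=(ga,\,gb,\,t+\kappa(g,a,b)).$$
It preserves a metric, quasi-isometric to $G$, in which $t\mapsto(a,b,t)$ is a geodesic from $b$ to $a$. The translations of $\R$ induce on the quotient the \emph{geodesic flow of $G$}. If $G$ is the fundamental group of a closed hyperbolic $3$-manifold, we take the usual action on $T^1\mathbb H^3$. The description of the orbits as geodesics gives:

\begin{enumerate}[label=(H\arabic*),start=4]
\item Suppose that $(a_n,b_n)\to(a,b)$ in $\partial^2G$ and that $g_n(a_n,b_n,t_n)$ stays in a compact set. If $t_n\to+\infty$, then $g_n^{-1}\to a$. If $t_n\to-\infty$, then $g_n^{-1}\to b$.
\end{enumerate}

\subsection{On dendrites}\label{s.dendrites}

A \emph{dendrite} is a compact, connected, locally connected metric space $D$ that has more than one point and contains no simple closed curve. Two points of $D$ are joined by a unique arc.

\begin{defi}
A \emph{branch} at $v\in D$ is a connected component of $D-\{v\}$. The number of branches is the \emph{valence} $\val(v)$. We call $v$ a \emph{tip} if $\val(v)=1$, and a \emph{branch point} if $\val(v)\geq3$. A \emph{finite subtree} is a connected union of finitely many arcs.
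\end{defi}

We need the following facts, for which we refer to \cite{Na}.
\begin{enumerate}[label=(D\arabic*)]
\item Branches are open. Tips exist, and an interior point of an arc is not a tip. In particular, the points that are not tips are dense.
\item For a finite subtree $T$, the first point map $r_T:D\to T$ is a continuous retraction.
\item For every $\varepsilon>0$ there is a finite subtree $T$ such that every component of $D-T$ has diameter less than $\varepsilon$.
\item If $\eta$ is a non-constant continuous map from $D$ to a metric space, then collapsing each connected component of each fiber of $\eta$ gives a dendrite. The induced map is constant on no arc.
\end{enumerate}

\subsection{On the dendrite of a hyperbolic mapping torus}\label{s.mappingtorus}

Let $H$ be a non-abelian free group of finite rank, or the fundamental group of a closed oriented surface of genus at least $2$. Suppose that $G=H\rtimes_\varphi\Z$ is hyperbolic. The group $G$ acts on $H$ by conjugation, hence also on $\partial H$.

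\begin{theorem}[\cite{CT,Mj1,Mj2,Fi}]\label{t.field}
The inclusion of $H$ in $G$ extends continuously to an equivariant map $\iota:\partial H\to\partial G$. There are a dendrite $D$ with an action of $G$ and continuous equivariant surjections
$$\partial H\xrightarrow{\ q\ }D\xrightarrow{\ \eta\ }\partial G\qquad\text{with}\qquad\iota=\eta\circ q .$$
\end{theorem}

Here $D$ is the quotient of $\partial H$ by the ending lamination associated to one of the two ends of $\Z$. This lamination is $G$-invariant, and $\iota$ identifies the endpoints of its leaves \cite{Mj2}. That the quotient is a dendrite is the main theorem of \cite{Fi}. By (D4), we may and will assume that $\eta$ is a Cannon--Thurston map.

\begin{defi}
An element $h\neq1$ of $G$ is \emph{simple} for a map $X\to\partial G$ if each of $h^+$ and $h^-$ has exactly one preimage.
\end{defi}

\begin{lemm}\label{l.simple}
Every $h\in H-\{1\}$ is simple for $\iota$ and for $\eta$.
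\end{lemm}

\begin{proof}
Let $p^\pm$ be the attracting and repelling points of $h$ in $\partial H$, so that $\iota(p^\pm)=h^\pm$. If $p\neq p^+$, then $h^{-n}\iota(p)=\iota(h^{-n}p)\to h^-$, and so $\iota(p)\neq h^+$. The same argument applies to $h^{-1}$. The statement for $\eta$ follows because $q$ is onto.
\end{proof}

When $H=\pi_1(S)$ and $\varphi$ is pseudo-Anosov, these objects have a classical description \cite{CT}. Let $(\cP,\cF^s,\cF^u)$ be the universal cover of $S$ with the lifted invariant foliations. This is the bifoliated plane of the suspension flow, and $G$ acts on it. The circle at infinity of $\cP$ is $\partial H$. The map $\iota$ is finite-to-one. The fibers of $q$ are the sets of ends of the leaves of $\cF^s$, together with singletons, and no two fibers are linked. Hence the branches at $v$ are the images of the components of $\partial H-q^{-1}(v)$, and
\begin{equation}\label{eq.valence}
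\val(v)=\#q^{-1}(v)\quad\text{for every }v\in D .
\end{equation}
Let $\ell:\cP\to D$ send a point to the class of the ends of its $\cF^s$-leaf. This map is equivariant. The branch points of $D$ are the images of the singular leaves. For a singular leaf $L$, the map $\ell$ induces a bijection between the components of $\cP-L$ and the branches at $\ell(L)$.

\section{On the circles associated to an invariant dendrite}

In this section we construct circle actions from dendrites, establish their basic properties, and prove Theorem \ref{t.free}.

\subsection{On the contour of a dendrite}

\begin{defi}
Let $D$ be a dendrite whose points all have finite valence. A \emph{ribbon structure} $\sigma$ on $D$ is the choice, for every branch point $v$, of a cyclic order $\sigma_v$ on the branches at $v$.
\end{defi}

No compatibility between different branch points is required.

\begin{prop}\label{p.contour}
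Suppose that $G$ acts on $D$ and preserves a ribbon structure $\sigma$. There exist an oriented circle $C_\sigma$ with an action of $G$, and a continuous equivariant map $c:C_\sigma\to D$, such that:
\begin{enumerate}
\item $\#c^{-1}(v)=\val(v)$ for every $v\in D$;
\item if $c(x),c(y),c(z)$ lie in three distinct branches at $v$, then the cyclic order of $(x,y,z)$ is the order of these branches for $\sigma_v$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal T$ be the set of finite subtrees that contain no tip of $D$. It is $G$-invariant and directed by inclusion. It has a cofinal sequence. Indeed, choose a dense sequence $(v_i)$ of points that are not tips. A point that is not a tip has two branches, each containing some $v_i$, so it lies in the subtree spanned by finitely many $v_i$.

The retractions $r_T$ identify $D$ with the inverse limit of the trees $T\in\mathcal T$. The map from $D$ to the limit is continuous, and it is onto by compactness. It is injective because the arc between two distinct points contains an element $T$ of $\mathcal T$, and $r_T$ distinguishes these points.

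Each $T\in\mathcal T$ inherits cyclic orders from $\sigma$, and can be embedded in the oriented plane so as to realize them. Cutting the plane along $T$ produces a boundary circle $C(T)$ with a continuous map onto $T$. The points of $C(T)$ above $v$ are the \emph{corners} at $v$, that is, the gaps between consecutive branches of $T$ at $v$. An endpoint of $T$ has one corner. We orient $C(T)$ so that it visits the branches at every point in their cyclic order.

If $T\subset T'$, then $T'$ is obtained from $T$ by attaching finitely many arcs, one after the other. Attaching an arc replaces one corner by a closed interval of corners. Collapsing these intervals gives a monotone, orientation preserving surjection $C(T')\to C(T)$ above $r_T$. Explicitly, a corner at $w\in T$ is sent to the corner of $T$ that contains it. A corner at $w\notin T$ is sent to the corner at $r_T(w)$ that contains the direction of $w$. These maps are compatible with composition, and we set
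$$C_\sigma=\varprojlim_{T\in\mathcal T}C(T).$$
The inverse limit of a sequence of circles under monotone surjections is a circle \cite{Ca}. The maps $C(T)\to T$ induce a continuous surjection $c:C_\sigma\to D$. Every $g\in G$ induces compatible orientation preserving homeomorphisms $C(T)\to C(gT)$. Hence $G$ acts on $C_\sigma$, and $c$ is equivariant.

Suppose that $v$ is not a tip. Every sufficiently large $T$ contains $v$ and meets all its branches. For such trees, the bonding maps are bijective on the $\val(v)$ corners at $v$. This gives Item (1) for $v$.

Suppose that $v$ is a tip, and let $T\in\mathcal T$. Choose $T'\supset T$ in $\mathcal T$ containing an interior point of the arc from $r_T(v)$ to $v$. The $T'$-coordinate of a point of $c^{-1}(v)$ is a corner at $r_{T'}(v)\notin T$. Its $T$-coordinate is therefore the corner at $r_T(v)$ that contains the direction of $v$. Thus $c^{-1}(v)$ is a single point.

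Finally, let $x,y,z$ be as in Item (2). For large $T$, their projections to $C(T)$ lie above three distinct branches of $T$ at $v$, so they have the cyclic order prescribed by $\sigma_v$. The projection $C_\sigma\to C(T)$ is monotone and preserves the orientation, which proves Item (2).
\end{proof}

If $\eta:D\to\partial G$ is a Cannon--Thurston map, then so is
$$\xi_\sigma:=\eta\circ c:C_\sigma\to\partial G .$$
Indeed, $c$ is finite-to-one, so the image under $c$ of an arc contains an arc.

\subsection{On Cannon--Thurston maps defined on the circle}

Item (1) of the next lemma was proved for minimal actions of negatively curved manifold groups in \cite{FMP}, by a different method.

\begin{lemm}\label{l.circle}
Let $\xi:S^1\to\partial G$ be a Cannon--Thurston map.
\begin{enumerate}
\item The map $\xi$ is onto and uniformly finite-to-one.
\item The action on $S^1$ is faithful and minimal.
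\item If $h$ is simple for $\xi$ and $\xi(x^\pm)=h^\pm$, then $h^n\to x^+$ uniformly on compact subsets of $S^1-\{x^-\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
By (H1), $\xi$ is onto and the action is faithful. Give $S^1$ length $1$. Choose $\varepsilon>0$ such that points whose images are at distance more than $\delta_0$ are at distance at least $\varepsilon$.

Let $x_1,\dots,x_m$ be distinct preimages of $a$, in cyclic order. Between $x_i$ and $x_{i+1}$, choose $y_i$ with $\xi(y_i)\neq a$. Let $(g_n)$ be a zooming sequence at $a$. Then $\xi(g_nx_i)\to a'$ and $\xi(g_ny_i)\to b'$. For large $n$, the points $g_nx_i$ and $g_ny_i$ therefore cut the circle into $2m$ arcs of length at least $\varepsilon$. This proves Item (1).

Suppose that $K\neq S^1$ is a non-empty closed invariant set, and let $J$ be a component of its complement. The stabilizer of $J$ fixes an endpoint of $J$, hence a point of $\partial G$. By (H1), it accumulates on at most two points of $\partial G$. Let $a\in\xi(J)$ and let $(g_n)$ be a zooming sequence at $a$. As $\xi$ is not constant on $J$, the arcs $g_nJ$ eventually have length at least $\varepsilon$. They are components of $S^1-K$, so after passing to a subsequence they all equal $g_0J$. The elements $g_n^{-1}g_0$ then stabilize $J$ and converge to $a$. Hence $\xi(J)$ has at most two points. Since $\xi(J)$ is connected, $\xi$ is constant on $J$, a contradiction. This proves Item (2).

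If $K\subset S^1-\{x^-\}$ is compact, then $\xi(K)$ misses $h^-$, so $\xi(h^nK)$ converges to $h^+$. The only preimage of $h^+$ is $x^+$, and Item (3) follows by compactness.
\end{proof}

\subsection{On the existence of invariant ribbon structures}

\begin{lemm}\label{l.branch}
Let $\eta:D\to\partial G$ be a Cannon--Thurston map defined on a dendrite.
\begin{enumerate}
\item The valences in $D$ are bounded, and there are finitely many orbits of branch points.
\item If $h$ is simple for $\eta$, then the preimages of $h^+$ and $h^-$ are tips.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $\varepsilon>0$ such that points of $D$ whose images are at distance more than $\delta_0$ are at distance at least $\varepsilon$. Let $T$ be the finite subtree given by (D3).

Let $B_1,\dots,B_m$ be distinct branches at $v$, with $m\geq3$. Choose $w_i\in B_i$ with $\eta(w_i)\neq\eta(v)$, and let $(g_n)$ be a zooming sequence at $\eta(v)$. For large $n$, each $g_nw_i$ is at distance at least $\varepsilon$ from $g_nv$. Each branch $g_nB_i$ then has diameter at least $\varepsilon$, and so meets $T$. Hence $g_nv$ is a point of $T$, of valence at least $m$ in $T$. As $T$ is a finite tree, this proves Item (1).

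Let $v^\pm$ be the preimage of $h^\pm$. For $w\neq v^+$ we have $\eta(h^{-n}w)\to h^-$, hence $h^{-n}w\to v^-$. By Item (1), some power of $h$ preserves every branch at $v^+$. Every such branch therefore contains $v^-$, and so there is only one. The same argument applies to $v^-$.
\end{proof}

\begin{coro}\label{c.simple}
Let $G=H\rtimes\Z$ and $D$ be as in Section \ref{s.mappingtorus}. Let $\sigma$ be a ribbon structure on $D$ that is invariant under $G_n=H\rtimes n\Z$, for some $n\geq1$. Then the action of $G_n$ on $C_\sigma$ is faithful and minimal, $\xi_\sigma$ is a uniformly finite-to-one Cannon--Thurston map, and every non-trivial element of $H$ is simple for $\xi_\sigma$.
\end{coro}

\begin{proof}
We have $\partial G_n=\partial G$, so Lemma \ref{l.circle} applies. The last statement follows from Lemmas \ref{l.simple} and \ref{l.branch}, because a tip has one preimage in $C_\sigma$.
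\end{proof}

\begin{proof}[Proof of Theorem \ref{t.free}]
Let $G=F\rtimes_\varphi\Z$. By Corollary \ref{c.simple}, it suffices to find a ribbon structure on $D$ that is invariant under some $G_n$.

Let $V$ bound the valences, and let $v$ be a branch point. Its stabilizer fixes $\eta(v)$, so it is trivial or generated by one element $g_v\neq1$. In the second case, $g_v\notin F$. Otherwise $g_v$ would be simple, and $v$ would be a tip by Lemma \ref{l.branch}. Let $n_v\geq1$ be the absolute value of the image of $g_v$ in $\Z$. This number only depends on the orbit of $v$. We can therefore choose a common multiple $n$ of all the numbers $V!\,n_v$.

If $g_v^m\in G_n$, then $V!$ divides $m$, and $g_v^m$ preserves every branch at $v$. Thus the stabilizer in $G_n$ of any branch point acts trivially on its branches. Choose a cyclic order at one point of each $G_n$-orbit of branch points, and transport it by $G_n$. This defines the required ribbon structure.
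\end{proof}

\section{On circle bundles over fibered hyperbolic manifolds}

We now prove Theorem \ref{t.main}, in three steps:

\begin{enumerate}[label=\textbf{Step \arabic*:},leftmargin=*]
\item every invariant ribbon structure gives a smooth Anosov flow (Lemma \ref{l.flow});
\item these flows realize every Euler number between $2-2g$ and $2g-2$ (Lemma \ref{l.euler} and Corollary \ref{c.range});
\item no other Euler number is possible (Proposition \ref{p.mw}).
\end{enumerate}

Fix $S$, $\varphi$ and $M$ as in the theorem. By Thurston's hyperbolization theorem, $M$ is hyperbolic. We set $H=\pi_1(S)$ and $G=\pi_1(M)$, and use the notation of Section \ref{s.mappingtorus}. Let $p_1,\dots,p_r$ be the numbers of prongs of the singularities of $\varphi$. The Euler--Poincar\'e formula gives
\begin{equation}\label{eq.index}
\sum_{j=1}^r(p_j-2)=4g-4 .
\end{equation}

Choose a lift to $\cP$ of the $j$-th singularity. Let $L_j$ be its stable leaf and let $v_j=\ell(L_j)$. The points $v_1,\dots,v_r$ represent the $G$-orbits of branch points. The stabilizer of $v_j$ is generated by the lift of $\varphi$ that fixes the singular point of $L_j$. By hypothesis, it preserves every branch at $v_j$. Consequently, \emph{any} choice of cyclic orders at $v_1,\dots,v_r$ extends uniquely to a $G$-invariant ribbon structure $\sigma$. We denote by $N_\sigma$ the oriented circle bundle $(\widetilde M\times C_\sigma)/G$.

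\subsection{On the flow associated to a ribbon structure}

\begin{lemm}\label{l.flow}
For every invariant ribbon structure $\sigma$, the manifold $N_\sigma$ carries a smooth Anosov flow.
\end{lemm}

\begin{proof}
By Theorem \ref{t.fmp} and Corollary \ref{c.simple}, we only have to show that almost every $a\in\partial\mathbb H^3$ has one preimage under $\xi_\sigma$. Fix a simple element $h$, and let $x^\pm$ be the preimages of $h^\pm$.

By ergodicity of the geodesic flow, for almost every $a$ a ray ending at $a$ accumulates on every vector of $T^1M$. In particular, it accumulates on the closed geodesic of $h$. This gives a sequence $(g_n)$ with $g_n^{-1}\to a$, $g_na\to h^+$ and $g_n\to h^-$.

Suppose that such a point $a$ has two preimages $x_1\neq x_2$. Choose $y_1$ and $y_2$, one in each of the two arcs between $x_1$ and $x_2$, that are not mapped to $a$. Then $\xi_\sigma(g_nx_i)\to h^+$ and $\xi_\sigma(g_ny_i)\to h^-$. Hence $g_nx_i\to x^+$ and $g_ny_i\to x^-$ for $i=1,2$. This is impossible, because $x^+\neq x^-$ and the pairs $\{g_nx_1,g_nx_2\}$ and $\{g_ny_1,g_ny_2\}$ are linked.
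\end{proof}

\subsection{On the Euler number of a ribbon structure}

We regard a cyclic order as a function on triples. It takes the values $\pm1$ on triples of distinct elements and $0$ on the others, and it is an alternating cocycle. Number the branches $B_1^j,\dots,B_{p_j}^j$ at $v_j$ in the order in which the components of $\cP-L_j$ appear in the oriented plane. Set
$$s_j(\sigma)=\sum_{i=2}^{p_j-1}\sigma_{v_j}\big(B^j_1,B^j_i,B^j_{i+1}\big).$$

\begin{lemm}\label{l.euler}
Up to a sign that does not depend on $\sigma$, the Euler number of $N_\sigma$ on $S$ is $\frac12\sum_j s_j(\sigma)$.
\end{lemm}

\begin{proof}
We first recall how an invariant cocycle is evaluated on $S$. Let $H$ act on a set $X$, and let $\omega:X^3\to\R$ be an invariant alternating cocycle. Triangulate $S$, and choose an equivariant map $f$ from the vertices of the lifted triangulation to $X$. Add up the numbers $\omega(f(u_0),f(u_1),f(u_2))$ over one positively oriented lift $(u_0,u_1,u_2)$ of each triangle. The sum $\langle\omega,S\rangle$ is the value on $[S]$ of the class of $\omega$ in $H^2(H;\R)$. It depends neither on the triangulation nor on $f$. For the cyclic order of a circle on which $H$ acts, it is $-2$ times the Euler number \cite{Io}.

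Let $X$ be the set of points of $D$ that are not branch points. For a branch point $v$ and $x\in X$, let $B_v(x)$ be the branch at $v$ containing $x$. Define
$$\omega(x,y,z)=\sum_v\sigma_v\big(B_v(x),B_v(y),B_v(z)\big),$$
where $v$ runs over the branch points. At most one term is non-zero, since at most one point of $D$ separates $x,y,z$ pairwise. Each term is an alternating cocycle. Hence $\omega$ is an invariant alternating cocycle on $X$. We compute $\langle\omega,S\rangle$ in two ways.

First, take $f$ with values in the set of tips. A tip has one preimage in $C_\sigma$, and three distinct tips are pairwise separated by a branch point. By Proposition \ref{p.contour}, $\omega$ coincides on tips with the cyclic order of $C_\sigma$. Thus $\langle\omega,S\rangle$ is $-2$ times the Euler number of the action of $H$ on $C_\sigma$.

For the second computation, choose disjoint small discs $P_1,\dots,P_r$ around the singularities, where $P_j$ is a standard $2p_j$-gon in the sense of \cite{Ia1}. Its boundary consists of $p_j$ stable and $p_j$ unstable segments, and we take the stable ones in regular leaves. Triangulate the closure of $S-\bigcup P_j$ so that:
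\begin{itemize}
\item every triangle is contained in a trivially bifoliated rectangle;
\item every vertex lies on a regular stable leaf;
\item the corners of the $P_j$ are vertices.
\end{itemize}
Triangulate each $P_j$ without new vertices, by joining one vertex of its boundary to all the others. We now take $f=\ell$.

A stable leaf meets a rectangle of $\cP$ in at most one segment. The rectangle therefore meets at most two components of the complement of this leaf. So the triangles outside the $P_j$ contribute $0$.

Consider the lift of $P_j$ centered at the singular point of $L_j$. Any stable leaf other than $L_j$ cuts it into at most two pieces, so only the term $v=v_j$ of $\omega$ can contribute. The vertices on its boundary visit the branches $B_1^j,\dots,B_{p_j}^j$ in this order, each at least once. We may take the common vertex of the triangles in $B^j_1$. A triangle then contributes exactly when its opposite edge goes from $B^j_i$ to $B^j_{i+1}$ with $2\leq i\leq p_j-1$. The total contribution of $P_j$ is therefore $s_j(\sigma)$, and $\langle\omega,S\rangle=\sum_js_j(\sigma)$.
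\end{proof}

\begin{coro}\label{c.range}
Every integer $k$ with $|k|\leq2g-2$ is the Euler number on $S$ of some $N_\sigma$.
\end{coro}

\begin{proof}
A cyclic order at $v_j$ is the same as a linear order on $B^j_2,\dots,B^j_{p_j}$, read starting from $B^j_1$. The term of index $i$ in $s_j(\sigma)$ equals $1$ if $B^j_i$ precedes $B^j_{i+1}$, and $-1$ otherwise. For $0\leq m_j\leq p_j-2$, the order
$$B^j_{m_j+2},\ B^j_{m_j+1},\ \dots,\ B^j_2,\ B^j_{m_j+3},\ \dots,\ B^j_{p_j}$$
gives $s_j(\sigma)=p_j-2-2m_j$. By \eqref{eq.index}, we get
$$\tfrac12\sum_js_j(\sigma)=2g-2-\sum_jm_j ,$$
and $\sum_jm_j$ takes every integer value from $0$ to $4g-4$.
\end{proof}

\begin{rema}
The action on $C_\sigma$ determines $\sigma$. Indeed, every branch contains the preimage of $h^+$ for some $h\in H-\{1\}$, because $q$ is onto and attracting points are dense in $\partial H$. By Proposition \ref{p.contour} and Lemma \ref{l.circle}, $\sigma$ can then be read from the cyclic order of the attracting fixed points in $C_\sigma$. We obtain $\prod_j(p_j-1)!$ actions, no two of which are conjugate by an orientation preserving homeomorphism. On the other hand, by \eqref{eq.valence}, every point of the sphere has the same number of preimages under $\xi_\sigma$ as under the classical map $\iota$.
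\end{rema}

\subsection{On the necessity of the Milnor--Wood inequality}

The following statement makes no assumption on the position of the flow with respect to the fibers. Its proof combines the study of the center of the fundamental group of a codimension one flow, which goes back to \cite{Gh88}, with the usual cocycle proof of the Milnor--Wood inequality \cite{Wo,Gh01}.

\begin{prop}\label{p.mw}
Let $N$ be an oriented circle bundle over a closed aspherical $3$-manifold $M$, and suppose that $N$ carries an Anosov flow. Then the Euler number of $N$ on any closed oriented surface of genus $g\geq2$ in $M$ is at most $2g-2$ in absolute value.
\end{prop}

\begin{proof}
Since $\dim N=4$, after reversing time we may assume that the weak stable foliation has codimension one. Let $\mathcal L$ be the leaf space of its lift to the universal cover. By \cite{Ve}, $\mathcal L$ is a simply connected, possibly non-Hausdorff $1$-manifold, and the flow is transitive. In particular, every orbit of $\pi_1(N)$ in $\mathcal L$ is dense. If a non-trivial element of $\pi_1(N)$ fixes a leaf, then it acts near this leaf as the holonomy along a multiple of a periodic orbit. Its fixed points in $\mathcal L$ are therefore isolated.

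The class $z$ of the fiber is central and has infinite order. If $z$ fixed a leaf, it would fix the dense orbit of this leaf. Hence $z$ has no fixed point in $\mathcal L$.

Such a homeomorphism has an axis \cite{Ba98,Fe}. This means that the set
$$A=\{x\in\mathcal L\ :\ zx\text{ separates }x\text{ from }z^2x\}$$
is non-empty and has a total order in which every $z$-orbit is unbounded in both directions. The order is determined by the separation relation of $\mathcal L$ and the condition $x<zx$. As $z$ is central, $\pi_1(N)$ preserves $A$ and its order.

Fix $x\in A$. Each $\gamma\in\pi_1(M)$ has a unique lift $\hat\gamma\in\pi_1(N)$ with $x\leq\hat\gamma x<zx$. For $\gamma_1,\gamma_2\in\pi_1(M)$ we have $x\leq\hat\gamma_1\hat\gamma_2x<z^2x$, and so
$$\hat\gamma_1\hat\gamma_2=z^{\epsilon(\gamma_1,\gamma_2)}\,\widehat{\gamma_1\gamma_2}\qquad\text{with }\epsilon(\gamma_1,\gamma_2)\in\{0,1\}.$$
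The cocycle $\epsilon$ represents the Euler class of $N$, up to sign. Over $\R$ it is cohomologous to $\epsilon-\frac12$, which is bounded by $\frac12$. The simplicial volume of a surface of genus $g$ is $4g-4$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Proposition \ref{p.mw} shows that (1) implies (2). Lemma \ref{l.flow} and Corollary \ref{c.range} show that (2) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
If $H_1(M;\Z)\cong\Z$, then evaluation on $S$ is an isomorphism from $H^2(M;\Z)$ to $\Z$. The bundle is thus determined by $k$, which proves Item (1).

For Item (2), suppose that $|k|\leq2g-2$. Let $M'$ be the mapping torus of a power of $\varphi$ that fixes its prongs. By hypothesis, $b_1(M')=1$. Theorem \ref{t.main} gives a bundle over $M'$ with Euler number $k$ on $S$ that carries an Anosov flow. Its Euler class differs from that of the pull-back of $N$ by a torsion class. A torsion class is the image of a homomorphism $\pi_1(M')\to\mathbb Q/\Z$ under the Bockstein map, so it vanishes in the finite cover defined by the kernel. Over this cover the two bundles are isomorphic, and the flow lifts.

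Conversely, in a finite cover of $M$, a component of the preimage of $S$ covers $S$ with some degree $m$. Both its Euler characteristic and the Euler number on it are multiplied by $m$, so Proposition \ref{p.mw} gives $|k|\leq 2g-2$.
\end{proof}

\begin{exam}\label{e.chain}
Let $a_1,b_1,\dots,a_g,b_g$ be a chain of simple closed curves in $S$: consecutive curves meet once, and the others are disjoint. Let $T_A$ and $T_B$ be the products of the Dehn twists along the $a_i$ and along the $b_i$. By Thurston's construction \cite{Th}, $\varphi=T_AT_B^{-1}$ is pseudo-Anosov. Moreover, there is a flat structure in which $T_A$ and $T_B^{-1}$ are affine with non-negative derivatives, $T_A$ fixes the horizontal separatrices, and $T_B$ fixes the vertical ones. Thus $\varphi$ maps into itself each sector of directions of positive slope at a singularity, and so it fixes its prongs.

The curves form a basis of $H_1(S;\Z)$, and the matrix $Q=(a_i\cdot b_j)$ is triangular with diagonal entries $\pm1$. Up to the sign of $Q$,
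$$\varphi_*-\mathrm{Id}=\begin{pmatrix}QQ^T&Q\\ Q^T&0\end{pmatrix},$$
which has determinant $\pm1$. Hence $H_1(M;\Z)\cong\Z$. Exactly $4g-3$ oriented circle bundles over $M$ carry an Anosov flow, and $M\times S^1$ is one of them.
\end{exam}

\section{On the associated Anosov flows in dimension 3}

The flow of Theorem \ref{t.fmp} is obtained from the geodesic flow by replacing one endpoint of each geodesic by a point of the circle. The resulting space is a manifold because $\partial G$ is a sphere. If we replace both endpoints, we obtain a manifold whatever $\partial G$ is.

\begin{prop}\label{p.three}
Let $\xi:S^1\to\partial G$ be a Cannon--Thurston map that admits a simple element. There is a closed orientable $3$-manifold $W$ with a transitive topological Anosov flow that has the geodesic flow of $G$ as a uniformly finite-to-one factor. Moreover, $\pi_1(W)$ surjects onto $G$.
\end{prop}

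\begin{proof}
Consider the open set
$$\Omega=\{(x,y)\in S^1\times S^1\ :\ \xi(x)\neq\xi(y)\},$$
and let $G$ act on $\Omega\times\R$ by
$$g(x,y,t)=\big(gx,\,gy,\,t+\kappa(g,\xi(x),\xi(y))\big).$$
The map $(x,y,t)\mapsto(\xi(x),\xi(y),t)$ to $\partial^2G\times\R$ is proper and equivariant. By Lemma \ref{l.circle}, it is onto and uniformly finite-to-one. The action on $\Omega\times\R$ is therefore proper and cocompact. It is free because $G$ is torsion-free. Hence $W=(\Omega\times\R)/G$ is a closed orientable $3$-manifold. The flow $\Phi^s(x,y,t)=(x,y,t+s)$ descends to $W$, and the geodesic flow of $G$ is a uniformly finite-to-one factor of it.

\medskip
\textbf{Claim 1.} The set $\Omega$ is connected. In particular, $W$ is connected and $\pi_1(W)$ surjects onto $G$.

\begin{proof}[Proof of Claim 1]
Let $E$ be the set of points of $S^1$ that are alone in their fiber. It is non-empty and invariant, hence dense. For $x\in E$, the arcs $\{x\}\times(S^1-\{x\})$ and $(S^1-\{x\})\times\{x\}$ are contained in $\Omega$. The union of all these arcs is connected and dense in $\Omega$.
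\end{proof}

Fix a compact set $K\subset\Omega\times\R$ such that the translates of its interior cover $\Omega\times\R$. Choose $\delta>0$ such that, for every $(x,y,t)\in K$, the closed arcs of radius $2\delta$ around $x$ and $y$ have disjoint images under $\xi$.

\medskip
\textbf{Claim 2.} For every $\varepsilon>0$ there is $s_0$ with the following property. Let $p=(x,y,t)\in K$, and suppose that $g\Phi^s(p)\in K$. If $s\geq s_0$, then $g$ maps the arc of radius $\delta$ around $y$ to an arc of length less than $\varepsilon$. If $s\leq-s_0$, the same holds for the arc around $x$.

\begin{proof}[Proof of Claim 2]
The two statements are symmetric, so we prove the first. Suppose that it fails for sequences $p_n=(x_n,y_n,t_n)$, $g_n$ and $s_n\to+\infty$. We may assume that $p_n\to(x,y,t)\in K$. By (H4), $g_n^{-1}\to\xi(x)$. We may also assume that $g_n$ converges to a point of $\partial G$.

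Let $I$ be the closed arc of radius $2\delta$ around $y$. The compact set $\xi(I)$ misses $\xi(x)$, so the diameter of $\xi(g_nI)$ tends to $0$ by (H2). Since $\xi$ is constant on no arc, the length of $g_nI$ tends to $0$. For large $n$, the arc $I$ contains the arc of radius $\delta$ around $y_n$, which is a contradiction.
\end{proof}

We can now identify the local stable and unstable sets of the flow on $W$. We compare nearby orbits by lifting them to a neighborhood of $K$ and reading their coordinates in $\Omega$. Let $p=(x,y,t)\in K$, and let $p'=(x',y',t')$ be close to $p$.

If $x'=x$, then Claim 2 shows that the two forward orbits stay close and are asymptotic, up to reparametrization. Conversely, suppose that the forward orbits stay close up to reparametrization, so that $gx'$ is within $\delta$ of $gx$ whenever $s\geq0$ and $g\Phi^s(p)\in K$. Apply the second statement of Claim 2 to the point $g\Phi^s(p)$, the time $-s$ and the element $g^{-1}$. Letting $s\to+\infty$, we get $x'=x$.

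The local stable sets are thus the plaques of the foliation $x=\text{constant}$. In the same way, the local unstable sets are the plaques of the foliation $y=\text{constant}$. The flow is therefore expansive, and its stable and unstable foliations are transverse and have no singularities. In other words, it is a topological Anosov flow \cite{IM,Sh}.

\medskip
\textbf{Claim 3.} The flow on $W$ is transitive.

\begin{proof}[Proof of Claim 3]
It suffices to show that $G$ acts topologically transitively on $\Omega$. Let $I\times J$ and $I'\times J'$ be products of open arcs contained in $\Omega$. Then $I\cap J=I'\cap J'=\emptyset$. By minimality, some conjugate $h$ of a simple element has its repelling fixed point in $I$, and some $f\in G$ maps the attracting fixed point of $h$ into $J'$. By Item (3) of Lemma \ref{l.circle}, for large $n$ the element $g=fh^n$ maps $S^1-I$ into $J'$. It follows that $gJ\subset J'$ and $gI\supset I'$. Hence $g(I\times J)$ meets $I'\times J'$.
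\end{proof}

This completes the proof of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.three}]
The geodesic flow of a finite index subgroup is a finite cover of the geodesic flow of $G$, so we may pass to such a subgroup. If $G=F\rtimes\Z$, then the proof of Theorem \ref{t.free} and Corollary \ref{c.simple} provide a Cannon--Thurston map with a simple element. If $G$ is the fundamental group of a closed hyperbolic $3$-manifold, then by \cite{Ag} we may assume that $G=\pi_1(S)\rtimes\Z$, with orientation preserving monodromy. In this case we use the map $\iota$ and Lemma \ref{l.simple}.

In both cases Proposition \ref{p.three} applies. By Shannon's theorem \cite{Sh}, a transitive topological Anosov flow on a closed orientable $3$-manifold is orbit equivalent to a smooth Anosov flow. Composing this orbit equivalence with the factor map gives the result.
\end{proof}

\begin{rema}
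The bifoliated plane of the flow on $W$ is the universal cover of $\Omega$, and the action of $\pi_1(W)$ on it is a strong Markovian action \cite{Ia2}. So every hyperbolic free-by-cyclic group is virtually the quotient of a group with a strong Markovian action. The quotient acts on an open subset of the torus, preserving the horizontal and vertical foliations.
\end{rema}

\end{document}
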